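# Sparse Legendre expansions from $s(\log N+\log^2 s)$ samples

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study how many random point evaluations are needed to recover, by $\ell_1$-minimization, every polynomial of degree less than $N$ with $s$ nonzero Legendre coefficients. We prove that $m\asymp s(\log N+\log^2 s)$ independent samples from the Chebyshev measure suffice for stable and robust recovery. For $s\le\exp(\sqrt{\log N})$ this is the optimal order, even among arbitrary linear measurements. The same count gives the restricted isometry property of the subsampled discrete Fourier matrix, which confirms the conjectured bound $s\log N$ in that range.

**Key words:** Legendre polynomials, compressive sensing, restricted isometry property, random Fourier matrices, Freiman isomorphisms.

**AMS Subject classification:** 41A10, 42A61, 42C05, 60B20, 94A20, 11B30.

## 1 Introduction

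A basic question of compressive sensing is how closely point samples can match the $s\log(N/s)$ Gaussian measurements that recover all $s$-sparse vectors in $\mathbb R^N$. Building on results for Fourier matrices [6, 15], Rauhut and Ward [14] showed that $s\log^3(s)\log N$ Chebyshev-distributed samples suffice for Legendre-sparse polynomials. Their preconditioner turns the Legendre system into a bounded orthonormal system, so later progress on such systems carries over. After work of Bourgain [3] and of Haviv and Regev [10], the theorem of Brugiapaglia, Dirksen, Jung and Rauhut [4] gives $s\log^2(s)\log N$.

Recently Burstein, Iosevich and Krause [5] reached $s\log(2s)\log(2eN/s)$ for unitary matrices whose entries have equal modulus. Boundedness and orthogonality alone cannot give more: Błasiok, Lopatto, Luh, Marcinek and Rao [2] proved that Walsh matrices need this many random rows once $s$ and $N/s$ exceed a power of $\log N$. For the discrete Fourier matrix, $s\log N$ rows are conjectured to suffice; see [2, 15].

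In this paper we go below the Walsh barrier for both the Legendre and the Fourier system, with the count
$$m\asymp s(\log N+\log^2 s).$$
It is of smaller order than the counts of [4, 14] whenever $s\to\infty$, and of smaller order than that of [5] if also $s=N^{o(1)}$. It is optimal for $s\le\exp(\sqrt{\log N})$.

The proof uses the fact that the integers have no torsion. We construct small families of frequency sets with the following property: a trigonometric polynomial that puts little coefficient mass on each of these sets has subgaussian tails, with a prefactor proportional to its energy. This estimate, Proposition 5.1, is the main new ingredient.

Several tools are borrowed. Splitting a large spectrum into a low-dimensional part and a subgaussian part follows the pattern of Chang's lemma [7]. We use the radial isotropic position of Barthe [1] and Forster [8]; an isotropic position is also applied to additive energies in [13]. Universal models and random models of additive sets are standard [17], as is Maurey's sampling argument. The decomposition by amplitude comes from [3, 10]. The idea of paying for all amplitudes with one entropy potential is due to [5], and the update rule is the exponentiated gradient rule of [11].

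Section 2 states the recovery theorem. Section 3 recalls restricted isometries and states a sampling theorem for trigonometric polynomials, from which Section 4 deduces the recovery theorem. Section 5 proves the tail estimate, and Section 6 proves the sampling theorem.

**Notation.** The letters $C,C',\gamma$ denote positive universal constants, which may change from line to line. We put $\sigma_s(c)_1=\min\{\|c-z\|_1: z\text{ is }s\text{-sparse}\}$. A *dyadic* number is an integer power of two.

Let $\mathbb T=\mathbb R/\mathbb Z$ and $e(x)=e^{2\pi ix}$. Lebesgue measure is written $|E|$, and $\|f\|_p$ refers to it. The space $\mathcal T_N$ consists of the real polynomials
$$f(x)=\sum_{n=0}^N(a_n\cos2\pi nx+b_n\sin2\pi nx),\qquad b_0=0.$$
We set $\mu_f(n)=|a_n|+|b_n|$, regard $\mu_f$ as a measure on the frequencies, and denote its total mass by $\|f\|_A$. Then $\|f\|_\infty\le\|f\|_A$ and $\sum_n\mu_f(n)^2\le4\|f\|_2^2$. The part of $f$ with frequencies in $S$ is $f_S$.

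## 2 Recovery of Legendre-sparse polynomials from fewer samples

Let $L_n$ be the Legendre polynomials, orthonormal for $dx/2$ on $[-1,1]$. Given points $x_1,\dots,x_m$, define the $m\times N$ matrix $\Phi$ and the diagonal preconditioner $\mathcal A$ of [14] by
$$\Phi_{j,n}=L_n(x_j)\quad(0\le n<N),\qquad \mathcal A_{j,j}=(\pi/2)^{1/2}(1-x_j^2)^{1/4}.$$
The samples of the polynomial $\sum_{n<N}c_nL_n$ form the vector $\Phi c$.

**Theorem 2.1.** *Let $N\ge2$, $1\le s\le N$ and*
$$m\ge Cs(\log N+\log^2s).\tag{1}$$
*Draw $x_1,\dots,x_m$ independently from the Chebyshev measure $\pi^{-1}(1-x^2)^{-1/2}dx$. With probability at least $1-e^{-\gamma m/s}$, the following holds for all $c\in\mathbb R^N$, all $\varepsilon\ge0$ and all data $y=\Phi c+\eta$ with $\|\mathcal A\eta\|_2\le\sqrt m\,\varepsilon$. Every solution $c^\#$ of*
$$\min_{z\in\mathbb R^N}\|z\|_1\quad\text{subject to}\quad\|\mathcal A\Phi z-\mathcal Ay\|_2\le\sqrt m\,\varepsilon$$
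*satisfies*
$$\|c-c^\#\|_2\le C'\Big(\frac{\sigma_s(c)_1}{\sqrt s}+\varepsilon\Big),\qquad \|c-c^\#\|_1\le C'\big(\sigma_s(c)_1+\sqrt s\,\varepsilon\big).\tag{2}$$

**Remark 2.2.**

(a) The sampling measure, the decoder and the error bounds are those of [14, Theorem 2.1]. For $s\ge2$ and $m\ge Cs\log^3(s)\log N$ we also recover the failure probability $N^{-\gamma\log^3s}$ stated there.

(b) If $\ell_1$-minimization recovers all $2k$-sparse vectors from $m$ linear measurements, then $m\ge k\log(N/4k)/\log9$ [9, Theorem 10.11]. Hence (1) is sharp up to a constant for $2\le s\le\exp(\sqrt{\log N})$.

(c) We do not determine the optimal order for larger $s$. For $s=N^\beta$ with fixed $0<\beta<1$, condition (1) has the same order as the count of [5]. For $s=N^{1-o(1)}$ their count, proved for a different class of matrices, is smaller.

## 3 Restricted isometry constants and trigonometric sampling

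**Definition 3.1.** The restricted isometry constant $\delta_s$ of a matrix $\Psi$ is the supremum of $\big|\|\Psi c\|_2^2-1\big|$ over all $s$-sparse unit vectors $c$.

We use the following standard result.

**Theorem 3.2** ([9, Theorem 6.12]). *Suppose that $\Psi$ has $\delta_{2s}\le1/3$ and that $\|\Psi c-y\|_2\le\varepsilon$. Then every minimizer $c^\#$ of $\|z\|_1$ subject to $\|\Psi z-y\|_2\le\varepsilon$ satisfies (2).*

Our bounds on restricted isometry constants come from the next theorem.

**Theorem 3.3.** *Let $N\ge2$, $s\ge1$ and $0<\delta\le1/2$. Let $\rho$ be a probability measure on $\mathbb T$ with $\rho([x,x+1/N))\le4/N$ for all $x$, and draw $X_1,\dots,X_m$ independently from $\rho$. If*
$$m\ge C\delta^{-5}s(\log N+\log^2m),\tag{3}$$
*then with probability at least $1-2\exp(-\delta^5m/s)$ every $f\in\mathcal T_N$ satisfies*
$$\Big|\frac1m\sum_{i=1}^mf(X_i)^2-\int f^2\,d\rho\Big|\le C'\delta\Big(\|f\|_2^2+\frac{\|f\|_A^2}{s}\Big).$$

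For fixed $\delta$, condition (3) follows from (1) with a larger constant. Indeed, $\log^2m\le2\log^2s+2\log^2(m/s)$, and the last term is $o(m/s)$ as $m/s\to\infty$.

**Corollary 3.4.** *Let $0<\delta<1$ and $m\ge C_\delta s(\log N+\log^2s)$. Draw $m$ rows independently and uniformly from the matrix $(e(kn/N))_{0\le k,n<N}$, and divide by $\sqrt m$. The resulting matrix has $\delta_s\le\delta$ over $\mathbb C$ with probability at least $1-e^{-\gamma_\delta m/s}$. The positive constants $C_\delta,\gamma_\delta$ depend only on $\delta$.*

*Proof.* Let $\rho$ be uniform on the points $k/N$. Apply Theorem 3.3, with a small multiple of $\delta$, to the real and imaginary parts of $\sum_nc_ne(nx)$. For an $s$-sparse unit vector $c$, both have $A$-norm at most $\sqrt{2s}$ and $L^2$-norm at most one. ∎

## 4 Proof of Theorem 2.1

The functions $Q_n(x)=(\pi/2)^{1/2}(1-x^2)^{1/4}L_n(x)$ are orthonormal for the Chebyshev measure, and $(\mathcal A\Phi)_{j,n}=Q_n(x_j)$. We need three classical facts [16, Theorems 7.3.3 and 8.21.13, and §4.9].

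- The bound $|Q_n|\le\sqrt3$ holds on $[-1,1]$.
- Uniformly for $n\ge1$ and $1/n\le\theta\le\pi-1/n$,
$$Q_n(\cos\theta)=\sqrt2\cos\big((n+\tfrac12)\theta-\tfrac\pi4\big)+O\big((n\sin\theta)^{-1}\big).$$
- The Fourier coefficients of $L_n(\cos\theta)$ are nonnegative and sum to $\sqrt{2n+1}$.

**Lemma 4.1.** *For every integer $K\ge2N$ there are $F_0,\dots,F_{N-1}\in\mathcal T_{2K}$ such that $\|F_n\|_A\le C$, $\|\sum_nc_nF_n\|_2\le4\|c\|_2$ for all $c$, and*
$$|F_n(x)-Q_n(\cos4\pi x)|\le C\sqrt{N/K},\qquad0\le x\le1/4.$$

*Proof.* Define an even, continuous, $2\pi$-periodic function by
$$R_n(\theta)=Q_n(\cos\theta)-\sqrt2\cos\big((n+\tfrac12)|\theta|-\tfrac\pi4\big),\qquad|\theta|\le\pi.$$
The first two facts give $|R_n(\theta)|\le C\min\{1,((n+1)|\sin\theta|)^{-1}\}$. So $R_n$ has $L^2$-norm at most $C(n+1)^{-1/2}$, and Cauchy–Schwarz gives $\sum_{|k|<2n+2}|\hat R_n(k)|\le C$.

We claim that
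$$|\hat R_n(k)|\le C(n+1)^{1/2}|k|^{-3/2},\qquad|k|\ge2n+2.\tag{4}$$
The Fourier coefficients of $|\sin\theta|^{1/2}$ are $O(|k|^{-3/2})$. To see this, integrate by parts once, and once more outside the $1/|k|$-neighborhoods of the zeros of $\sin\theta$. With the third fact, this gives the bound (4) for the term $Q_n(\cos\theta)$. Two integrations by parts on $[0,\pi]$ bound the coefficients of the other term by $C(n+1)/k^2$. This proves (4).

Let $R_n^K$ be the Fourier partial sum of $R_n$ of degree $K$, and put
$$F_n(x)=\sqrt2\cos\big(2\pi(2n+1)x-\tfrac\pi4\big)+R_n^K(4\pi x).$$
The bounds on $\|F_n\|_A$ and on the uniform error follow from the coefficient estimates.

The leading cosines are orthonormal on $\mathbb T$. Their combination with coefficients $c$ therefore has norm at most $2\|c\|_2$ for the uniform probability measure on $[0,1/4]$. By orthonormality of the $Q_n$ and evenness, $\sum_nc_nR_n$ has normalized $L^2$-norm at most $3\|c\|_2$. Truncation does not increase this norm, so $\|\sum_nc_nF_n\|_2\le4\|c\|_2$. ∎

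*Proof of Theorem 2.1.* Write $x_i=\cos4\pi X_i$ with $X_i$ uniform on $[0,1/4]$. Take $K=2Nm$ and apply Theorem 3.3 with degree $2K$ and a small constant $\delta$. This is allowed by (1), since $\log(2K)\le\log N+\log(4m)$.

Let $c\in\mathbb R^N$ be a $2s$-sparse unit vector and put $f=\sum_nc_nF_n$. Then $\|f\|_2\le4$ and $\|f\|_A\le C\sqrt s$. On $[0,1/4]$, the function $f$ is within $C\sqrt{s/m}$ of $\sum_nc_nQ_n(\cos4\pi x)$, whose mean square there is one. Hence
$$\Big|\frac1m\|\mathcal A\Phi c\|_2^2-1\Big|\le C\delta+C\sqrt{s/m}\le\frac13$$
for all such $c$ simultaneously. Now apply Theorem 3.2 to $\Psi=m^{-1/2}\mathcal A\Phi$. ∎

## 5 Tail estimates for spread spectra

In this section $P$ is an integer larger than a suitable universal constant.

**Proposition 5.1.** *There are families $\mathfrak C_d$, $d\ge1$, of subsets of $\{0,\dots,N\}$, depending only on $N$ and $P$, with*
$$\#\mathfrak C_d\le\exp\big(Cd(\log N+\log^2P)\big),\qquad\#S\le P^9\quad(S\in\mathfrak C_d),$$
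*and with the following property. Suppose that $F\in\mathcal T_N$, $\|F\|_A=1$, $0<r\le P$, and*
$$\mu_F(S)\le d/r\qquad\text{for all }d\ge1\text{ and }S\in\mathfrak C_d.\tag{5}$$
*Then, with a universal constant $C_0\ge4$, every integer $q\ge2$ satisfies*
$$\big|\{|F|>C_0\sqrt{q/r}\}\big|\le e^{-q}r\|F\|_2^2+1/P.\tag{6}$$

For given $q\ge2$, a *relation* in a set of integers is an identity $\sum_{i=1}^{2q}\epsilon_ia_i=0$ with signs $\epsilon_i=\pm1$. Repetitions are allowed, so shorter identities of even length are included by padding. Two sets are *$q$-isomorphic* if a bijection between them preserves relations in both directions. This is a signed version of Freiman isomorphism.

### 5.1 A moment inequality

The first lemma is a form of radial isotropic position [1, 8]. We include a proof.

**Lemma 5.2.** *Let $v_a$, $a\in T$, be finitely many vectors in a finite-dimensional real space $V$, with weights $\mu(a)>0$. Suppose that*
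$$\mu\{a:v_a\in W\}\le\dim(W)/r\qquad\text{for every subspace }W\subset V.\tag{7}$$
*Then all $v_a$ are nonzero, and $V$ has an inner product for which*
$$\sum_a\mu(a)\frac{\langle v_a,z\rangle^2}{|v_a|^2}\le\frac2r|z|^2,\qquad z\in V.$$

*Proof.* The case $W=\{0\}$ shows that $v_a\ne0$. Identify $V$ with a coordinate space, and for positive definite $M$ consider
$$\Lambda(M)=\frac r2\sum_a\mu(a)\log(v_a^TMv_a)-\log\det M+\operatorname{tr}M.$$
Choose $\kappa>0$ so that every linearly independent subfamily of the $v_a$ stays independent when its members are moved by at most $\kappa$. The $v_a$ within distance $\kappa$ of a $k$-dimensional subspace then span a space of dimension at most $k$. By (7), their mass is at most $k/r$.

Let $\lambda_1\le\lambda_2\le\cdots$ be the eigenvalues of $M$, and let $W_k$ be spanned by the first $k$ eigenvectors. Let $k(a)\ge1$ be the least $k$ with $\operatorname{dist}(v_a,W_k)\le\kappa$. Then
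$$v_a^TMv_a\ge\kappa^2\lambda_{k(a)},\qquad r\mu\{a:k(a)\le k\}\le k.$$
The sequence $\log^-\lambda_k=\max\{0,-\log\lambda_k\}$ is nonincreasing. Summation by parts gives
$$\Lambda(M)\ge r\mu(T)\log\kappa+\sum_k\big(\lambda_k-\log\lambda_k-\tfrac12\log^-\lambda_k\big).$$
The right side tends to infinity if any eigenvalue tends to $0$ or $\infty$. So $\Lambda$ has a minimizer, at which
$$\frac r2\sum_a\mu(a)\frac{v_av_a^T}{v_a^TMv_a}=M^{-1}-I\preceq M^{-1}.$$
Evaluate these quadratic forms at $Mz$, and take $\langle v,z\rangle=v^TMz$. ∎

**Lemma 5.3.** *In Lemma 5.2, let $T$ be a set of nonnegative integers, and suppose that each relation $\sum_i\epsilon_ia_i=0$ in $T$ implies $\sum_i\epsilon_iv_{a_i}=0$. If $g=\operatorname{Re}\sum_{a\in T}c_ae(ax)$ with $|c_a|\le\mu(a)$, then*
$$\int g^{2q}\le\Big(\frac{8q\,\mu(T)}r\Big)^{q-1}\sum_{a\in T}\mu(a)^2.$$

*Proof.* We run a heat flow in the geometry of Lemma 5.2. For $t\ge0$ put
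$$g_t(x)=\operatorname{Re}\sum_ac_ae^{-t|v_a|^2}e(ax),\qquad D_t(x)=\operatorname{Re}\sum_aic_ae^{-t|v_a|^2}e(ax)\,v_a.$$
Pairing $D_t(x)$ with a unit vector and using Cauchy–Schwarz and Lemma 5.2, we get
$$|D_t(x)|^2\le b(t):=\frac2r\sum_a\mu(a)|v_a|^2e^{-2t|v_a|^2}.$$

Let $I_k(t)=\int g_t^{2k}$ for $1\le k\le q$. Expanding the power writes $I_k$ as a sum over identities $\sum_{i\le2k}\epsilon_ia_i=0$. Differentiation in $t$ multiplies the corresponding term by
$$-\sum_i|v_{a_i}|^2=\sum_{i\ne j}\langle\epsilon_iv_{a_i},\epsilon_jv_{a_j}\rangle,$$
where equality holds because $\sum_i\epsilon_iv_{a_i}=0$. Each ordered pair $(i,j)$ contributes $-\int g_t^{2k-2}|D_t|^2$ in total. Thus, for $k\ge2$,
$$-I_k'(t)=2k(2k-1)\int g_t^{2k-2}|D_t|^2\le2k(2k-1)\,b(t)\,I_{k-1}(t).$$
We have $I_1(t)\le\sum_a\mu(a)^2$, and $I_k(t)\to0$ as $t\to\infty$. Induction on $k$ gives
$$I_k(t)\le\frac{(2k)!}{2(k-1)!}\Big(\int_t^\infty b\Big)^{k-1}\sum_a\mu(a)^2.$$
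Finally, $\int_0^\infty b=\mu(T)/r$ and $(2q)!/(2(q-1)!)\le q^2(2q)^{q-1}\le(8q)^{q-1}$. ∎

### 5.2 Counting large spectra

The next bound does not depend on the size of the frequencies. This is what separates $\log N$ from $\log^2s$ in (1).

**Lemma 5.4.** *Let $q\ge2$ and $1/P\le t\le1$. There is a list $\mathcal L(q,t)$ of at most $\exp(Cqt^{-2}\log^2P)$ sets of integers, each of size at most $P^9$, with the following property. For every Borel function $u:\mathbb T\to[-P,P]$ with $\|u\|_1\le1$, the set $\{n:|\hat u(n)|\ge t\}$ is contained in a set that is $q$-isomorphic to a member of the list.*

*Proof.* Put $M=P^{30q}$ and $\zeta=P^{-20q}$. Let $\mathcal W$ be the set of functions $w:\{1,\dots,M\}^2\to[-P,P]$ with $M^{-2}\sum_j|w(j)|\le10$. Write
$$\hat w(\xi)=M^{-2}\sum_jw(j)e(-j\cdot\xi),\qquad\xi\in\mathbb T^2,$$
and let $\|\xi\|$ be the distance from $\xi$ to zero in the maximum metric.

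*Step 1: a net.* For $w\in\mathcal W$, consider the random function that equals $10\operatorname{sgn}(w(j))e(-j\cdot\xi)$ with probability $|w(j)|/(10M^2)$, and is zero otherwise. Its mean is $\hat w$. Its law is at most $P$ times the fixed law that gives mass $1/2$ to zero and mass $1/(4M^2)$ to each signed exponential.

The average of $k=\lceil Ct^{-2}\log M\rceil$ independent copies is uniformly within $t/20$ of $\hat w$ with probability at least $1/2$. This follows from Hoeffding's inequality on a grid of mesh $M^{-2}$, since the functions involved are $CM$-Lipschitz. Under the fixed law, the same event has probability at least $P^{-k}/2$.

These events are disjoint for functions $\hat w$ that are more than $t/10$ apart. Hence $\{\hat w:w\in\mathcal W\}$ has a uniform $t/10$-net $\mathcal N$ of size at most $2P^k\le\exp(Cqt^{-2}\log^2P)$.

*Step 2: restriction to a random progression.* Given $u$, let $\Gamma=\{n:|\hat u(n)|\ge P^{-4}\}$. Since $\|u\|_2^2\le P$, we have $\#\Gamma\le P^9$ and $\sum_\Gamma|\hat u(n)|\le P^5$. The real function $u_0=u-\sum_\Gamma\hat u(n)e(nx)$ satisfies
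$$|u_0|\le2P^5,\qquad\sum_n|\hat u_0(n)|^4\le P^{-7}.$$
Choose $x\in\mathbb T$ and $y\in\mathbb T^2$ independently and uniformly. Set $w(j)=u(x+j\cdot y)$ and $w_0(j)=u_0(x+j\cdot y)$. We claim that each of the following has probability at least $9/10$:

(i) $w\in\mathcal W$;

(ii) $\|ny\|>4q\zeta$ for every nonzero signed sum $n$ of $2q$ elements of $\Gamma$;

(iii) $\|\hat w_0\|_\infty\le t/20$.

Markov's inequality gives (i). The failure probability of (ii) is at most $(2P^9)^{2q}(8q\zeta)^2\le1/10$. For (iii), the polynomial $\hat w_0^{\,2}$ has at most $4M^2$ terms, so
$$\|\hat w_0\|_\infty^4\le4M^2\int|\hat w_0|^4=4M^{-6}\sum_{j_1+j_4=j_2+j_3}\ \prod_{i=1}^4w_0(j_i).$$
If $j_2-j_1$ and $j_3-j_1$ are linearly independent, then $x+j_1\cdot y$, $(j_2-j_1)\cdot y$ and $(j_3-j_1)\cdot y$ are independent and uniform. The product then has expectation $\sum_n|\hat u_0(n)|^4$. There are at most $M^6$ quadruples in all, and at most $2M^5$ are not of this kind. Therefore
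$$\mathbb E\|\hat w_0\|_\infty^4\le4P^{-7}+128P^{20}/M\le5P^{-7},$$
and (iii) follows from Markov's inequality and $t\ge1/P$. Fix $x,y$ satisfying (i)–(iii).

*Step 3: reading off the relations.* With $\Delta(\xi)=M^{-2}\sum_je(j\cdot\xi)$,
$$\hat w(\xi)=\sum_{n\in\Gamma}\hat u(n)e(nx)\Delta(ny-\xi)+\hat w_0(\xi).$$
Since $|\Delta(\xi)|\le1/(2M\|\xi\|)$, the terms with $\|ny-\xi\|>\zeta$ contribute at most $P^{5-10q}\le t/20$.

Choose $G\in\mathcal N$ within $t/10$ of $\hat w$, and put $\Xi=\{\xi:|G(\xi)|\ge t/2\}$. For each $\xi\in\Xi$ there must be some $n(\xi)\in\Gamma$ with $\|n(\xi)y-\xi\|\le\zeta$, and it is unique by (ii). If $|\hat u(n)|\ge t$, then (ii) also gives $|G(ny)|\ge4t/5$. So $\Sigma=\{n(\xi):\xi\in\Xi\}\subset\Gamma$ contains every such $n$.

By (ii), for all $\xi_1,\dots,\xi_{2q}\in\Xi$ and all signs,
$$\sum_i\epsilon_in(\xi_i)=0\iff\Big\|\sum_i\epsilon_i\xi_i\Big\|\le2q\zeta.$$
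By padding, this criterion also decides whether $n(\xi)=n(\xi')$. Thus $G$ determines $\Sigma$ up to $q$-isomorphism. Put one such $\Sigma$ on the list for each $G$ that occurs. ∎

### 5.3 Proof of Proposition 5.1

*The families.* Given $q$ and a finite set $\Sigma\subset\mathbb Z$, let $V_\Sigma$ be the real vector space generated by symbols $v_a$, $a\in\Sigma$, subject to $\sum_i\epsilon_iv_{a_i}=0$ for each relation in $\Sigma$. For $R\subset\Sigma$ put
$$\operatorname{cl}(R)=\{a\in\Sigma:v_a\in\operatorname{span}(v_b:b\in R)\}.$$
Let $\mathfrak C_d$ consist of all sets $\operatorname{cl}(R)\cap\{0,\dots,N\}$ that arise from the following data:

- an integer $q\ge2$ and a dyadic $t\in[1/P,1]$ with $qt^{-2}\le d$;
- a set $\Sigma$ that is $q$-isomorphic to some $\Sigma_0\in\mathcal L(q,t)$;
- a set $R\subset\Sigma\cap\{0,\dots,N\}$ with $\#R\le d$.

An isomorphism $\iota:\Sigma_0\to\Sigma$ identifies $V_{\Sigma_0}$ with $V_\Sigma$. Moreover, $v_a\mapsto\iota(a)$ extends to a linear functional on $V_{\Sigma_0}$. Hence the set of integers $\operatorname{cl}(R)$ is determined by $q$, $\Sigma_0$, the subset $\iota^{-1}(R)$, and the values of $\iota$ on that subset. It follows that
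$$\#\mathfrak C_d\le d^2\exp(Cd\log^2P)\big(1+P^9(N+1)\big)^d,$$
which gives the asserted bound.

*A large spectrum.* Write $\mu=\mu_F$, $h=C_0\sqrt{q/r}$ and $E=\{|F|>h\}$. Suppose that (6) fails. Then $4/P\le h<1$, and
$$|E|>1/P,\qquad|E|>e^{-q}h^{-2}\sum_n\mu(n)^2.\tag{8}$$
The function $u=\operatorname{sgn}(F)\mathbf 1_E/|E|$ is admissible in Lemma 5.4, and
$$h\le\int uF\le\sum_n\mu(n)|\hat u(n)|.$$
Let $T_t=\{n:\mu(n)>0,\ |\hat u(n)|\ge t\}$, and let $t_0\in[h/4,h/2)$ be dyadic. Summing over dyadic $t\in[t_0,1]$, we have $|\hat u(n)|\le t_0+\sum_tt\,\mathbf 1\{|\hat u(n)|\ge t\}$. Thus $\sum_tt\,\mu(T_t)\ge h/2$. Since $\sum_t(h/t)^{1/3}<8$, some such $t$ satisfies
$$\mu(T_t)\ge\tfrac1{16}(h/t)^{4/3}.\tag{9}$$
Fix this $t$, and take $\Sigma\supset T_t$ from Lemma 5.4.

*Its low-dimensional part.* Choose $R\subset T_t$ to maximize $\mu(T_t\cap\operatorname{cl}R)-4\#R/r$. Put
$$\alpha=\mu(T_t\cap\operatorname{cl}R),\qquad T=T_t\setminus\operatorname{cl}R,\qquad\beta=\mu(T).$$
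Comparison with the empty set gives $\#R\le r\alpha/4$. The vectors $v_a$, $a\in T$, that lie in a subspace $W$ are spanned by at most $\dim W$ of them. Adding these to $R$ cannot increase the maximum, so $T$ satisfies (7) with $r/4$ in place of $r$.

Take $g$ as in Lemma 5.3, with $|c_a|=\mu(a)$ and with phases chosen so that $\int ug=\sum_{a\in T}\mu(a)|\hat u(a)|\ge t\beta$. Hölder's inequality, Lemma 5.3 and (8) give
$$(t\beta)^{2q}\le\frac1{|E|}\int g^{2q}\le e^qh^{2q}\Big(\frac{32\beta}{C_0^2}\Big)^{q-1}.$$
Take $C_0$ large. Since $(q-1)/(2q)\ge1/4$, we obtain $t\beta/h\le e^{1/2}(32\beta/C_0^2)^{1/4}$, and therefore $\beta\le\frac1{32}(h/t)^{4/3}$. By (9) and $h/t\le4$,
$$\alpha\ge\tfrac1{32}(h/t)^{4/3}\ge\tfrac1{81}(h/t)^2.$$
Consequently $2\le qt^{-2}\le81r\alpha/C_0^2\le r\alpha/4$.

It follows that $\operatorname{cl}(R)\cap\{0,\dots,N\}$ belongs to $\mathfrak C_d$ for $d=\lceil r\alpha/4\rceil\le r\alpha/2$. Its mass is at least $\alpha>0$, while (5) bounds it by $\alpha/2$. This contradiction proves (6). ∎

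## 6 Proof of Theorem 3.3

Set
$$H=\delta^5m/s,\qquad P=m^4,\qquad J=\lceil\log_4m\rceil,$$
and take the families $\mathfrak C_d$ for this $P$. By (3), we have $\log N+\log^2m\le H\le m$, and we may assume that $m$ exceeds any fixed universal constant.

### 6.1 Reduction to a finite set

The hypothesis on $\rho$ enters only through the inequality
$$\int\phi(|F|/3)\,d\rho\le C\int_{\mathbb T}\phi(|F|)\,dx,\qquad F\in\mathcal T_N,\tag{10}$$
valid for nonnegative, nondecreasing, convex $\phi$. To prove it, let $K_n=\sum_{|k|<n}(1-|k|/n)e(kx)$ be the Fejér kernel. Since $F=F*(2K_{2N}-K_N)$, we have $|F|/3\le\kappa*|F|$ for the probability density $\kappa=(2K_{2N}+K_N)/3$. The bound $\kappa(x)\le CN/(1+N^2x^2)$ on $[-1/2,1/2]$ gives $\kappa*\rho\le C$. Jensen's inequality now yields (10).

We generate the sample in two steps. First draw points $Y_{i,k}$, $i\le m$, $k\le P^5$, independently from $\rho$. Then, independently for each $i$, let $X_i$ be a uniformly chosen entry of the $i$th row. The $X_i$ have the required joint law. Let $\rho_X,\rho_Y$ be the empirical measures of the two collections, with $L^2$-norms $\|\cdot\|_X,\|\cdot\|_Y$.

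With probability at least $1-e^{-m}$, all $F\in\mathcal T_N$ with $\|F\|_A\le1$ and all $t\ge0$ satisfy
$$\rho_Y(|F|>t+1/P)\le\rho(|F|>t)+1/P,\qquad\Big|\|F\|_Y^2-\int F^2d\rho\Big|\le1/P.\tag{11}$$
Indeed, let $\phi:\mathbb R\to[0,1]$ be $2P$-Lipschitz with $\phi(0)=0$. Symmetrization, the contraction principle and the maximal inequality for subgaussian variables [12] give
$$\mathbb E\sup_{\|F\|_A\le1}\Big|\int\phi(F)\,d(\rho_Y-\rho)\Big|\le CP\sqrt{\frac{\log N}{mP^5}}\le\frac1{2P}.$$
By the bounded differences inequality, the supremum exceeds $1/P$ with probability at most $e^{-mP^3/2}$. Apply this to $\min\{y^2,1\}$ and to the functions $\min\{(2P|y|-k)_+,1\}$ for $0\le k\le2P$. This gives (11).

From now on, fix $Y$ satisfying (11).

### 6.2 Approximants with short descriptions

We adapt the entropic descent of [5] to a growing set of frequencies. Let $U_0\subset U_1\subset\cdots$ be subsets of $\{0,\dots,N\}$ of size at most $D$, and let $\|F\|_A\le1$. We maintain positive weights $w_\phi$ on the atoms $\phi=\pm\cos2\pi nx,\ \pm\sin2\pi nx$, and write $g=\sum_\phi w_\phi\phi$.

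At the start of stage $k$, the atoms whose frequencies are new in $U_k$ enter with weight $1/(4D)$. Then, while some $y\in Y$ has $|F_{U_k}(y)-g(y)|>2^{-k}$, we make the *correction*
$$w_\phi\leftarrow w_\phi\exp\big(\epsilon2^{-k-1}\phi(y)\big),\qquad\epsilon=\operatorname{sgn}\big(F_{U_k}(y)-g(y)\big).$$
Whenever the total weight exceeds one, we immediately rescale it to one. Let $g_k$ be the function $g$ at the end of stage $k$, and let $n_k$ be the total number of corrections made by then.

**Lemma 6.1.** *Every stage terminates, $|F_{U_k}-g_k|\le2^{-k}$ on $Y$, and $\sum_k4^{-k}n_k\le C\log(4D)$.*

*Proof.* Write $F=\sum_\phi p_\phi\phi$ with $p_\phi\ge0$ and $\sum_\phi p_\phi\le1$. Consider the nonnegative potential
$$\sum_\phi\big(p_\phi\log(p_\phi/w_\phi)-p_\phi+w_\phi\big),$$
summed over the atoms present. All insertions together increase it by at most $\log(4D)+1$. Rescaling from total weight $W>1$ changes it by at most $\log W+1-W\le0$. A correction with $\tau=2^{-k-1}$ changes it by
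$$-\epsilon\tau F_{U_k}(y)+\sum_\phi w_\phi\big(e^{\epsilon\tau\phi(y)}-1\big)\le-\tau|F_{U_k}(y)-g(y)|+\tau^2\le-\tau^2.$$
Hence $\sum_k4^{-k-1}(n_k-n_{k-1})\le\log(4D)+1$, where $n_{-1}=0$. Summing a geometric series finishes the proof. ∎

We use the procedure in two ways. Either every $U_k$ equals $\{0,\dots,N\}$ and $D=N+1$, or the $U_k$ are unions of members of the families $\mathfrak C_d$ and $D=P^{10}$.

In both cases, given $Y$, the function $g_k$ is determined by a finite word, its *record*. The record lists the sets added, the signed points used in corrections, and the ends of stages. Assign the cost $C_1dH$ to a letter $S\in\mathfrak C_d$. Assign the cost $C_1\log m$ to each signed point, to the end-of-stage marker, and to the full frequency set.

For large universal $C_1$, the sum of $e^{-\text{cost}}$ over all letters is at most $1/2$. Adding costs along words, the corresponding sum over all nonempty words is at most one.

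For a bounded function $\varphi:\mathbb R\to\mathbb R$ and a fixed $g$, conditional independence gives
$$\mathbb E\Big[\exp\sum_i\varphi(g(X_i))\,\Big|\,Y\Big]\le\exp\Big(m\int(e^{\varphi(g)}-1)\,d\rho_Y\Big).$$
Below we use at most $C(J+1)^2\le e^H$ functions $\varphi$, from a collection depending only on $m$ and $\delta$. By Markov's inequality and a union bound, with probability at least $1-e^{-H}$,
$$\int\varphi(g)\,d\rho_X\le\int(e^{\varphi(g)}-1)\,d\rho_Y+\frac{\ell+2H}m\tag{12}$$
holds for all these $\varphi$ and all $g$ having a record of cost $\ell$.

Assume (12) from now on. The total failure probability is at most $2e^{-H}$, and the rest of the proof is deterministic.

### 6.3 The large values of a spread polynomial

**Lemma 6.2.** *Let $F\in\mathcal T_N$ with $\|F\|_A=1$ satisfy (5) for some $0<r\le4^J$. Let $\omega$ be the dyadic number with $14C_0\le\omega\sqrt r<28C_0$, and put $t_*=\omega\sqrt{8\log m}$. For $Z\in\{X,Y\}$ the following hold.*

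*(a) $\|F\mathbf 1_{\{|F|>6t_*\}}\|_Z^2\le CH/m$.*

*(b) Suppose that the frequencies of $F$ lie in a union of sets $S_i\in\mathfrak C_{d_i}$ with $\sum_id_i\le4r$. Then, for every dyadic $\theta\ge8\omega$,*
$$\|F\mathbf 1_{\{|F|>\theta\}}\|_Z^2\le C(\omega/\theta)^4\|F\|_2^2+CH/m.$$

*Proof.* Put $\omega_0=2C_0r^{-1/2}\ge m^{-1/2}$. For $z\ge\omega_0$, use (6) with $q=\lceil z^2/\omega_0^2\rceil+1$ to get
$$|\{|F|>z\}|\le r\|F\|_2^2e^{-z^2/\omega_0^2}+1/P.$$
Apply (10) with $\phi(y)=(y-z)_+$ and integrate this tail, using $|F|\le1$. The result is
$$\rho(|F|>6z)\le Cr\|F\|_2^2e^{-z^2/\omega_0^2}+C/(zP).$$
Taking $z=t/7$ and using (11), we obtain
$$\rho_Y(|F|>t)\le C\omega^{-2}\|F\|_2^2e^{-t^2/\omega^2}+m^{-3},\qquad t\ge\omega.\tag{13}$$
Note also that $\omega\ge2^{-J}$.

(a) By (13), $\rho_Y(|F|>t_*)\le m^{-2}$. This settles the case $Z=Y$.

For $Z=X$, run the procedure on the full frequency set. If $k\ge0$ and $2^{-k}\ge t_*$, then $k\le J$, and on $Y$
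$$\{|F|>3\cdot2^{-k}\}\subset\{|g_k|>2\cdot2^{-k}\}\subset\{|F|>t_*\}.$$
Apply (12) to $g_k$ with $\varphi(y)=\log(m)\,\mathbf 1\{|y|>2\cdot2^{-k}\}$. The integral on its right is at most $1/m$, and $\ell\le C(n_k+k+1)\log m$. Dividing by $\log m$ gives
$$m\,\rho_X(|F|>3\cdot2^{-k})\le C(n_k+k+H).$$
Each value in $(6t_*,1]$ lies in $(3\cdot2^{-k},6\cdot2^{-k}]$ for one of these $k$. By Lemma 6.1,
$$m\|F\mathbf 1_{\{|F|>6t_*\}}\|_X^2\le C\sum_k4^{-k}(n_k+k+H)\le CH.$$

(b) We may assume $\theta<1$. Run the procedure with every $U_k$ equal to $\bigcup_iS_i$, which has at most $4rP^9\le P^{10}$ elements. Stop at the stage with $2^{-k}=\omega$. This gives $g$ with $|F-g|\le\omega$ on $Y$ and with record cost
$$\ell\le CrH+C\omega^{-2}\log^2m\le C\omega^{-2}H.$$
Take
$$\varphi(y)=\min\{y^2/(8\omega^2),\log m\}\,\mathbf 1\{|y|>\theta/2\}.$$
If $\varphi(g)>z>0$ at a point of $Y$, then $|F|\ge|g|/2>\max\{\omega\sqrt{2z},\theta/4\}$ there. By (13),
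$$\int(e^{\varphi(g)}-1)\,d\rho_Y=\int_0^{\log m}e^z\rho_Y(\varphi(g)>z)\,dz\le C\omega^{-2}\|F\|_2^2e^{-\theta^2/(32\omega^2)}+m^{-2}.$$
At points of $Y$ where $\theta<|F|\le6t_*$, we have $|g|\ge|F|/2$, and hence $F^2\le288\omega^2\varphi(g)$. Use (12) for $Z=X$, and $\varphi\le e^\varphi-1$ for $Z=Y$. In both cases
$$\|F\mathbf 1_{\{\theta<|F|\le6t_*\}}\|_Z^2\le C\|F\|_2^2e^{-\theta^2/(32\omega^2)}+CH/m.$$
Together with (a), this proves (b). ∎

### 6.4 Completion of the proof

By homogeneity, assume $\|f\|_A\le1$ and $\|f\|_2\le s^{-1/2}$. In view of (11), it suffices to show that
$$\big|\|f\|_X^2-\|f\|_Y^2\big|\le C\delta/s.\tag{14}$$

*Splitting the frequencies.* We select sets in rounds $j=0,\dots,J-1$. In round $j$, as long as some $S\in\mathfrak C_d$, for some $d$, contains uncovered frequencies of total $\mu_f$-mass greater than $d\,4^{-j-1}$, we select it. Its frequencies then count as covered.

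Let $U_j$ be the union of the sets selected up to round $j$. Let $f_j$ be the part of $f$ first covered in round $j$, and let $f_J$ be the part never covered. Put $\alpha_j=\|f_j\|_A$, so that $\sum_j\alpha_j\le1$.

The indices $d$ of the sets selected in round $j$ sum to at most $4^{j+1}\alpha_j$. In particular, $\#U_{J-1}\le4^JP^9\le P^{10}$. Moreover, $\mu_{f_j}(S)\le d\,4^{-j}$ for all $S\in\mathfrak C_d$. This is trivial for $j=0$, and otherwise holds because round $j-1$ ended.

Thus, whenever $\alpha_j>0$, Lemma 6.2 applies to $F=f_j/\alpha_j$ with $r=4^j\alpha_j$. Part (b) is available for $j<J$.

*Removing large values.* Put $\lambda=448C_0\delta^{-1/2}$ and
$$B=|f_J|+\sum_{j<J}|f_j|\,\mathbf 1\{|f_j|>\lambda2^{-j}\}.$$
For $j<J$, let $\theta$ be the largest dyadic number not exceeding $\lambda2^{-j}/\alpha_j$. Then $\omega/\theta\le\sqrt{\delta\alpha_j}/8$, so Lemma 6.2(b) gives
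$$\big\|f_j\mathbf 1\{|f_j|>\lambda2^{-j}\}\big\|_Z\le C\alpha_j\big(\delta\|f_j\|_2+\sqrt{H/m}\big).$$
Lemma 6.2(a) gives
$$\|f_J\|_Z\le C2^{-J}\sqrt{\log m}+C\sqrt{H/m}\le C\sqrt{H/m}.$$
Summing, and using $\|f_j\|_2\le\|f\|_2$, we get
$$\|B\|_Z\le C\delta s^{-1/2},\qquad Z\in\{X,Y\}.\tag{15}$$

*Comparing amplitudes.* Run the procedure for $f$ with the sets $U_0,\dots,U_{J-1}$. The record of $g_j$ has cost
$$\ell_j\le CH\sum_{i\le j}4^i\alpha_i+C(n_j+j+1)\log m.$$
Lemma 6.1 with $D=P^{10}$ therefore gives
$$\sum_{j<J}4^{-j}\ell_j\le CH+C\log^2m\le CH.\tag{16}$$
Set $\tau_j=4\lambda\delta^{-1}2^{-j}$. Since $f_{U_j}=f_0+\dots+f_j$, we have on $Y$
$$|f-g_j|\le B+2\lambda2^{-j}=B+\delta\tau_{j+1}.$$
Define
$$\psi_j(y)=\int_{\tau_{j+1}}^{\tau_j}2z\,\mathbf 1\{|y|>z\}\,dz,\qquad G=\Big(\sum_{j<J}\psi_j(g_j)\Big)^{1/2}.$$
Let $z\in[\tau_{j+1},\tau_j]$. The inequality $|g_j|>z$ implies $|f|+B>(1-\delta)z$, and it is implied by $|f|-B>(1+\delta)z$. Integrating in $z$ and using $|f|\le1\le\tau_0$, we obtain on $Y$
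$$(1-\delta)G\le|f|+B,\qquad|f|\le(1+\delta)(G+\tau_J)+B.\tag{17}$$
Here $\tau_J\le C\delta^{-3/2}m^{-1/2}\le C\delta s^{-1/2}$.

Apply (12) to $g_j$ with $\varphi=\pm\delta\tau_j^{-2}\psi_j$. Since $|\varphi|\le\delta$, we have $e^\varphi-1\le\varphi+\delta|\varphi|$. Multiply by $\tau_j^2/\delta$, sum over $j$, and use (16):
$$\big|\|G\|_X^2-\|G\|_Y^2\big|\le\delta\|G\|_Y^2+C\delta^{-4}\frac Hm=\delta\|G\|_Y^2+\frac{C\delta}s.\tag{18}$$

By (10) and (11), $\|f\|_Y\le Cs^{-1/2}$. Then (15), (17) and (18) show that $\|G\|_Y$ and $\|G\|_X$ are at most $Cs^{-1/2}$. Using (15) and (17) again,
$$\big|\|f\|_Z-\|G\|_Z\big|\le C\delta s^{-1/2},\qquad Z\in\{X,Y\}.$$
Together with (18), this proves (14), and hence Theorem 3.3. ∎
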